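\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
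\numberwithin{equation}{section}

\begin{document}

\title{{\bf Cohomological rigidity of partial flag varieties \\ among Fano manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complex Fano manifold is homogeneous if its integral cohomology ring is that of the variety of flags $V_1 \subset \cdots \subset V_k \subset {\mathbb C}^N$, where $\dim V_i = i$ and $k \geq 3$. The integer $N$ is arbitrary, and nothing is assumed about characteristic classes. The same holds for isotropic flags in a symplectic vector space. For flags in ${\mathbb C}^N$ the statement is false when $k = 2$. When $k = 1$ it is Fujita's conjecture on projective space, which we do not settle.

The proof rests on bounds for the order of vanishing, along a hyperplane, of the volume polynomial of a cohomology class. These bounds determine the ample cone and force certain extremal contractions to be projectivizations of rank $2$ vector bundles. From these bundles we recover first a projective space and then the tautological flag.
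\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
This paper concerns the problem of recognizing rational homogeneous spaces from their topology. By work of Hirzebruch--Kodaira and Yau \cite{HK,Yau}, a compact K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to it, and Brieskorn \cite{Brieskorn} obtained results of the same kind for quadrics. In these arguments the Pontryagin classes are used to determine the canonical class. Fujita \cite{Fujita} conjectured that for Fano manifolds much less information is needed: a Fano manifold with the integral cohomology ring of $\PP^n$ should be $\PP^n$. This is known in small dimensions; see \cite{Fujita,LW} and the survey \cite{DebarreSurvey}.

The same question can be asked for any rational homogeneous space $G/P$: must a Fano manifold with the integral cohomology ring of $G/P$ be homogeneous? When the Picard number is at least $2$, some positivity hypothesis is needed. Already $\pone \times \pone$ and the flag threefold carry non-homogeneous K\"ahler structures; see \cite[\S 4]{KThung} for the latter.

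The best understood case of higher Picard number is that of the complete flag varieties $G/B$. Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW} characterized them as the Fano manifolds all of whose elementary contractions are smooth $\pone$-fibrations. Weber and Wi\'sniewski \cite{WW} proved that they are rigid under Fano deformation, and Watanabe \cite{Watanabe} has recently obtained topological and numerical characterizations of them among Fano manifolds. For partial flag varieties, Li \cite{Li} treated the weaker problem of rigidity under Fano deformation for simply laced groups, when the Picard number is one less than the rank. Kotschick and Terzi\'c \cite{KT} found constraints on the Hodge and Chern numbers of K\"ahler manifolds with the cohomology ring of the point-line flag variety.

We answer the question for two families of partial flag varieties. Let $V$ be a complex vector space of dimension $N$. Write $F_k(V)$ for the variety of flags $V_1 \subset \cdots \subset V_k \subset V$ with $\dim V_i = i$. If $V$ is equipped with a symplectic form, we require $V_k$ to be isotropic. In the absence of a form, the smooth manifold underlying $F_k(V)$ is $U(N)/(U(1)^k \times U(N-k))$, which has several invariant complex structures. These give the varieties $F_{p,r}(V)$, $p + r = k$, of flags of subspaces of dimensions $1,\ldots,p,N-r,\ldots,N-1$.

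\begin{thmintro}[See Theorem \ref{thm:main}]
\label{thmintro:main}
Suppose $k \geq 3$, and let $X$ be a Fano manifold such that $H^*(X,\Z)$ and $H^*(F_k(V),\Z)$ are isomorphic as graded rings.
\begin{itemize}
\item[i)] If $V$ has no form and $N > k$, then $X \cong F_{p,r}(V)$ for some $p,r \geq 0$ with $p + r = k$.
\item[ii)] If $V$ is symplectic and $N \geq 2k$, then $X \cong F_k(V)$.
\end{itemize}
\end{thmintro}

In particular, a compact K\"ahler manifold of positive Ricci curvature that is homotopy equivalent to one of these flag varieties is homogeneous. Part (i) is false for $k = 2$ and every even $N \geq 4$; see Example \ref{ex:twostep}.

To see what has to be overcome, let $m$ be the dimension of the fibers of the projective bundle $F_k(V) \to F_{k-1}(V)$. The complete flag varieties are the case $m = 1$. Their degree $2$ classes satisfy a positive definite quadratic relation, which implies at once that no elementary contraction has a fiber of dimension $\geq 2$. For $m \geq 2$ there is no quadratic relation at all. Moreover, $X$ turns out to have a contraction whose general fiber is a Fano $m$-fold with a polarization of degree one. Since we do not know $c_1(X)$, identifying this fiber directly is a problem of the same nature as Fujita's conjecture. We never study that fiber, and work instead with the contractions described by the next result.

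\begin{thmintro}[See Theorems \ref{thm:amplecone} and \ref{thm:ponebundles}]
\label{thmintro:contractions}
Under the hypotheses of \textup{Theorem \ref{thmintro:main}}, the ample cone of $X$ corresponds to the ample cone of one of the invariant complex structures on $F_k(V)$. Every elementary contraction of $X$ whose general fiber is a curve is the projectivization of a rank $2$ vector bundle.
\end{thmintro}

To a subvariety $E \subset X$ we attach the polynomial $a \mapsto a^{\dim E} \cdot E$ on $H^2(X,\R)$. A birational elementary contraction produces a subvariety of some codimension $q$ whose polynomial is divisible by the $q$-th power of a linear form, and so does a jumping fiber of a $\pone$-fibration. In Section \ref{s:polynomials} we show that, for $k \geq 3$, the cohomology ring contains no classes of the required kind.

\begin{remintro}
Our proof covers $m = 1$, but we claim novelty only for $m \geq 2$; for complete flag varieties see \cite{Watanabe}, where a parity argument with Stiefel--Whitney classes also appears. The use of the hard Lefschetz theorem to constrain extremal contractions is due to Wi\'sniewski \cite{WisNef}. Recognizing projective space as a cone of rational curves through a point goes back to Mori \cite{Mori} (see also \cite{CMSB}), and flag varieties were reconstructed from families of rational curves in \cite{MOSW,OSWW}. We prove nothing about Fujita's conjecture itself, about orthogonal flags, or about flag varieties with more than one gap in the sequence of dimensions.
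\end{remintro}

\subsubsection*{Overview of sections}
Section \ref{s:preliminaries} fixes notation and states the facts about flag varieties and Mori theory that we use. Section \ref{s:polynomials} takes place entirely inside the cohomology ring and establishes the bounds on orders of vanishing. These bounds are applied to extremal contractions in Section \ref{s:contractions}. Theorem \ref{thmintro:main} is proved in Section \ref{s:classification}.

\section{Review of flag varieties and Fano manifolds}
\label{s:preliminaries}
This section contains only known material. Varieties are defined over ${\mathbb C}$. An element of a free abelian group is called \emph{indivisible} if it is not of the form $d\alpha$ with $d \geq 2$; in particular it is non-zero.

\subsubsection*{Flag varieties as towers of projective bundles}
We speak of the \emph{linear case} when $V$ has no form and of the \emph{symplectic case} otherwise, and we set $\epsilon = 1$ and $\epsilon = 2$ respectively. Abbreviate $F_i(V)$ to $F_i$, write $V_i$ also for the tautological bundles, and put $x_i = -c_1(V_i/V_{i-1})$. The projection $F_i \to F_{i-1}$ is the bundle of lines in
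\[
E_i = V/V_{i-1} \quad \text{(linear case)}, \qquad E_i = V_{i-1}^{\perp}/V_{i-1} \quad \text{(symplectic case)}.
\]
Its fibers have dimension $m_i = N-i$ and $m_i = N-2i+1$ respectively. We put $m = m_k$, which we always assume to be positive, and $n = \dim F_k$. The projective bundle formula and the Whitney formula give
\begin{equation}
\label{eqn:relations}
\sum_{j} c_j(E_i)\, x_i^{m_i+1-j} = 0, \qquad \sum_j c_j(E_i)\,t^j = \prod_{l < i} (1 - x_l^{\epsilon}t^{\epsilon})^{-1}.
\end{equation}

\begin{lem}
\label{lem:ring}
The ring $H^*(F_k,\Z)$ has the following properties.
\begin{itemize}
\item[i)] The monomials $x_1^{j_1} \cdots x_k^{j_k}$ with $0 \leq j_i \leq m_i$ form a basis.
\item[ii)] One has $x_1^N = 0$, and for $k \geq 2$ the class $x_2^{m_2+1}$ lies in the ideal $(x_1)$.
\item[iii)] Every permutation of the $x_i$ is induced by a diffeomorphism of $F_k$. In the symplectic case, so is every change of signs of the $x_i$.
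\item[iv)] One has $c_1(F_k) \equiv (m+1)(x_1 + \cdots + x_k) \bmod 2$.
\end{itemize}
\end{lem}

\begin{proof}
The first two statements follow from the projective bundle formula and \eqref{eqn:relations}. A Hermitian metric identifies $F_k$ with a space of $k$-tuples of mutually orthogonal lines $(L_1,\ldots,L_k)$, with $x_i = -c_1(L_i)$, and the lines may be permuted. In the symplectic case we choose a metric compatible with a quaternionic structure $J$, and we may also replace $L_i$ by $JL_i$. The last statement follows from $c_1(F_k) = \sum_i \big((m_i+1)x_i + c_1(E_i)\big)$.
\end{proof}

\subsubsection*{Chambers and invariant complex structures}
Write elements of $H^2(F_k,\R)$ as $a = \sum a_i x_i$, and regard the $a_i$ as linear forms. By \cite[\S 24]{BH} there is a constant $c \neq 0$ such that
\begin{equation}
\label{eqn:volume}
\int_{F_k} a^n = c \prod_i a_i^m \prod_{i<j} (a_i^{\epsilon} - a_j^{\epsilon}).
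\end{equation}
A \emph{root} is a real linear form dividing this polynomial. In the linear case the roots are thus the non-zero multiples of the $a_i$ and of the $a_i - a_j$. A \emph{chamber} is a connected component of the set where no root vanishes.

Every chamber is the ample cone of an invariant complex structure on $F_k$ \cite[\S\S 13--14]{BH}. In the symplectic case, all chambers are conjugate under the symmetries of Lemma \ref{lem:ring}(iii) to the ample cone $a_1 > \cdots > a_k > 0$ of $F_k$. In the linear case, a permutation carries any chamber to one of the chambers
\begin{equation}
\label{eqn:chamber}
a_1 > \cdots > a_p > 0 > a_{p+1} > \cdots > a_k, \qquad 0 \leq p \leq k.
\end{equation}
Put $r = k-p$. View $F_{p,r} = F_{p,r}(V)$ as the variety of pairs of flags $V_1 \subset \cdots \subset V_p \subset V$ and $W_1 \subset \cdots \subset W_r \subset V^*$ such that $W_r$ annihilates $V_p$. It is identified with the smooth manifold $F_k$ by $V_i/V_{i-1} = L_i$ and $W_j/W_{j-1} = L_{k+1-j}^*$. Then
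\[
y_j := -c_1(W_j/W_{j-1}) = -x_{k+1-j},
\]
and \eqref{eqn:chamber} is the ample cone of $F_{p,r}$. Its closure is generated by the Pl\"ucker classes
\[
\omega_i = x_1 + \cdots + x_i \quad (1 \leq i \leq p), \qquad \omega'_j = y_1 + \cdots + y_j \quad (1 \leq j \leq r).
\]
It follows in both cases that \emph{every class lying in a chamber satisfies the hard Lefschetz theorem}.

\subsubsection*{Some Mori theory}
Let $X$ be a Fano manifold. By Kodaira vanishing, nef line bundles on $X$ have no higher cohomology, and $\Pic(X) = H^2(X,\Z)$. We write $\OO(x)$ for the line bundle with class $x$, and we regard classes of curves as linear forms on $H^2(X,\R)$.

\begin{thm}[{\cite[Theorems 3.3 and 3.7]{KM}}]
\label{thm:contraction}
The nef cone of $X$ is rational polyhedral. For every nef line bundle $L$ there are a normal projective variety $Y$, a morphism $g: X \to Y$ with $g_*\OO_X = \OO_Y$, and an ample line bundle $H$ on $Y$ with $g^*H \cong L$. A line bundle of degree zero on all curves contracted by $g$ is pulled back from $Y$.
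\end{thm}

We call $g$ the \emph{contraction defined by} $L$. It is \emph{elementary} if $L$ lies in the relative interior of a facet of the nef cone. The contracted curves are then those whose classes lie on the extremal ray dual to the facet.

\begin{thm}[{\cite{Ionescu}, \cite[Theorem 1.1]{WisContr}}]
\label{thm:IW}
Let $f$ be a birational elementary contraction of $X$, and let $\lambda \geq 1$ be the least value of $-K_X$ on a rational curve contracted by $f$. Let $E$ be a component of maximal dimension of the exceptional locus, and let $e$ be the dimension of the general fiber of $E \to f(E)$. Then $e \geq \operatorname{codim} E + \lambda - 1$.
\end{thm}

\begin{thm}[{\cite[II.2.11--2.14 and \S II.5]{Kollar}}]
\label{thm:unsplit}
Let $M'$ be an irreducible component of the normalized space of rational curves on $X$. Assume that every effective $1$-cycle in the class of these curves is irreducible and reduced. Then $M'$ is a normal projective variety. The universal family $\U \to M'$ is a smooth morphism with fibers $\pone$, which the evaluation morphism $\U \to X$ maps birationally onto the corresponding curves. Only finitely many members of the family pass through two given distinct points of $X$.
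\end{thm}

\begin{rem}
\label{rem:degree}
Suppose $\Phi: Z \to Y$ is a surjective morphism from a projective manifold to a projective variety of dimension $d$, and $H_1,\ldots,H_d$ are nef line bundles on $Y$. The product of the classes $\Phi^*H_i$ is the class of a general fiber multiplied by the integer $(H_1 \cdots H_d)$. If this product is indivisible, then $(H_1 \cdots H_d) = 1$.
\end{rem}

\section{Volume polynomials and their orders of vanishing}
\label{s:polynomials}
Here we attach a polynomial to each cohomology class of $F_k$ and estimate its order of vanishing along a hyperplane. The hard Lefschetz theorem gives a first estimate, Lemma \ref{lem:lefschetz}, which just fails to be strong enough for our purposes. We improve it in Propositions \ref{prop:nonroot} and \ref{prop:root} by expanding along the projective bundle $F_k \to F_{k-1}$. This is where the hypothesis $k \geq 3$ is needed.

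\subsubsection*{The bounds coming from hard Lefschetz}
\begin{defn}
The \emph{volume polynomial} of a class $\sigma \in H^{2q}(F_k,\R)$ is
\[
P_{\sigma}(a) = \int_{F_k} \sigma\, e^{a} = \frac{1}{(n-q)!}\int_{F_k} \sigma\, a^{n-q}.
\]
For a non-zero real linear form $\ell$ and a non-zero polynomial $P$, we write $\ord_{\ell} P$ for the largest $j$ such that $\ell^j$ divides $P$.
\end{defn}

Writing $\partial_i = \partial/\partial a_i$, we have $\partial_i P_{\sigma} = P_{x_i\sigma}$. The cohomology ring is generated in degree $2$, so Poincar\'e duality shows that $P_\sigma = 0$ only if $\sigma = 0$. By Lemma \ref{lem:ring}(iii), the set of volume polynomials of classes of a given degree is stable under permutations of the variables.

\begin{lem}
\label{lem:lefschetz}
Suppose $k \geq 2$ and $0 \neq \sigma \in H^{2q}(F_k,\R)$.
\begin{itemize}
\item[i)] If $\ell$ is not a root, then $\ord_{\ell} P_{\sigma} \leq q$.
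\item[ii)] If $\ell = a_1 - a_2$, then $\ord_{\ell} P_{\sigma} \leq q+1$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose $\ell^j$ divides $P_{\sigma}$, where $1 \leq j \leq n-q$. All derivatives of $P_{\sigma}$ of order $j-1$ vanish on $\ker \ell$. For $a \in \ker \ell$, the class $\sigma a^{n-q-j+1}$ therefore pairs trivially with every monomial of degree $j-1$ in the $x_i$. Hence
\[
\sigma\, a^{n-q-j+1} = 0 \qquad \text{for all } a \in \ker \ell.
\]
If $\ell$ is not a root, we can choose $a$ in a chamber, and $j = q+1$ contradicts the hard Lefschetz theorem.

For (ii), let $B$ be the variety of flags $V_2 \subset \cdots \subset V_k$, which has dimension $n-1$. The pullback $a$ of an ample class on $B$ lies in $\ker \ell$. The cohomology of $F_k$ is free over that of $B$ on $1$ and $x_1$, so we may write $\sigma = \sigma_0 + \sigma_1 x_1$. If $j = q+2$, then $a^{n-1-2q}$ annihilates both $\sigma_0 \in H^{2q}(B,\R)$ and $\sigma_1 \in H^{2q-2}(B,\R)$. Both classes vanish by the hard Lefschetz theorem on $B$, a contradiction.
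\end{proof}

\subsubsection*{Expansion along a projective bundle}
\begin{lem}
\label{lem:expansion}
Let $\sigma \in H^{2q}(F_k,\R)$, and write $P_{\sigma} = \sum_j g_j\, a_k^j/j!$ with $g_j \in \R[a_1,\ldots,a_{k-1}]$. There are polynomials $h_0,\ldots,h_m$, where $h_j$ is the volume polynomial of a class in $H^{2(q+j-m)}(F_{k-1},\R)$, such that
\begin{equation}
\label{eqn:expansion}
\sum_{j \geq 0} g_j t^j = \prod_{i<k}(1 - t^{\epsilon}\partial_i^{\epsilon}) \sum_{j=0}^m h_j t^j.
\end{equation}
In particular, if $\sigma \neq 0$ and $j$ is the least index with $g_j \neq 0$, then $j \leq m$, $g_j = h_j$, and $h_i = 0$ for $i < j$.
\end{lem}

\begin{proof}
Let $\pi: F_k \to F_{k-1}$ be the projection. By the projection formula, $g_j$ is the volume polynomial of $\pi_*(\sigma x_k^j)$. Define classes $\tau_j \in H^{2(q+j-m)}(F_{k-1},\R)$ by
\[
\sum_j \tau_j t^j = \Big(\sum_i c_i(E_k)\, t^i\Big)\Big(\sum_j \pi_*(\sigma x_k^j)\, t^j\Big).
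\]
The first relation in \eqref{eqn:relations} shows that $\tau_j = 0$ for $j > m$. Set $h_j = P_{\tau_j}$. The second relation in \eqref{eqn:relations} now gives \eqref{eqn:expansion}.
\end{proof}

By symmetry, the lemma applies equally to the expansion in powers of any $a_i$.

\subsubsection*{Hyperplanes that meet a chamber}
\begin{prop}
\label{prop:nonroot}
In the linear case, suppose $k \geq 3$ and $m \geq 2$. If $\ell$ is not a root, $q \geq 1$ and $0 \neq \sigma \in H^{2q}(F_k,\R)$, then $\ord_{\ell} P_{\sigma} < q$.
\end{prop}

\begin{proof}
Assume that $\ell^q$ divides $P_{\sigma}$. Write $\ell = \sum u_i a_i$, and put $s = \sum u_i$ and $\ell_i = \ell - u_i a_i$. Each $\ell_i$ is non-zero because $\ell$ is not a root. Call the index $i$ \emph{good} if $\ell_i$ is not a root. We claim that
\begin{equation}
\label{eqn:good}
m u_i = -s \qquad \text{for every good index } i.
\end{equation}

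To prove this we may take $i = k$. In the notation of Lemma \ref{lem:expansion}, the first non-zero coefficient $g_j = h_j$ is divisible by $\ell_k^q$. Lemma \ref{lem:lefschetz}(i), applied to $F_{k-1}$, gives
\[
q \leq \ord_{\ell_k} h_j \leq q + j - m.
\]
Hence $j = m$ and $\ord_{\ell_k} h_m = q$. We can therefore write
\[
m!\,P_{\sigma} = a_k^m\, (\ell_k + u_k a_k)^q\, (R_0 + R_1 a_k + \cdots),
\]
where the $R_i$ are independent of $a_k$, $h_m = \ell_k^q R_0$, and $\ell_k$ does not divide $R_0$. Modulo $\ell_k^q$, the coefficient of $a_k^{m+1}$ on the right is $q u_k \ell_k^{q-1}R_0$. By \eqref{eqn:expansion}, the same coefficient is
\[
\frac{g_{m+1}}{m+1} = -\frac{(\partial_1 + \cdots + \partial_{k-1})h_m}{m+1} \equiv -\frac{q(s-u_k)}{m+1}\,\ell_k^{q-1}R_0 \pmod{\ell_k^q}.
\]
Thus $(m+1)u_k = u_k - s$, which is \eqref{eqn:good}.

If all indices were good, summing \eqref{eqn:good} would give $ms = -ks$, so $s = 0$ and $\ell = 0$. Hence some $\ell_i$ is a root. If this root is a multiple of a coordinate, then $\ell$ involves exactly two variables. Since $k \geq 3$, there is an index $j$ with $u_j = 0$, and it is good. Then $s = 0$, which makes $\ell$ a root.

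After permuting and rescaling, we are left with $\ell = a_1 - a_2 + u a_3$, where $s = u \neq 0$. If $u \neq 1$, the index $1$ is good and \eqref{eqn:good} gives $u = -m$. If $u \neq -1$, the index $2$ is good and \eqref{eqn:good} gives $u = m$. Since $m \geq 2$, no value of $u$ satisfies both implications.
\end{proof}

\subsubsection*{The hyperplanes $a_i = a_j$}
\begin{prop}
\label{prop:root}
In either the linear or the symplectic case, suppose $k \geq 3$. If $\ell = a_i - a_j$ with $i \neq j$, $q \geq 2$ and $0 \neq \sigma \in H^{2q}(F_k,\R)$, then $\ord_{\ell} P_{\sigma} < q$.
\end{prop}

\begin{proof}
We may take $\ell = a_1 - a_2$. Assume that $\ell^q$ divides $P_{\sigma}$. Since $\ell$ does not involve $a_k$, every $g_j$ in Lemma \ref{lem:expansion} is divisible by $\ell^q$. If $j$ is the least index with $g_j \neq 0$, Lemma \ref{lem:lefschetz}(ii) for $F_{k-1}$ gives $q \leq q+j-m+1$. So only $h' := h_{m-1}$ and $h := h_m$ can be non-zero, and at least one of them is.

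For $i \geq 3$, the operator $1 - t^{\epsilon}\partial_i^{\epsilon}$ and its power series inverse preserve divisibility by $\ell^q$. By \eqref{eqn:expansion}, all coefficients in $t$ of
\begin{equation}
\label{eqn:twofactors}
(1 - t^{\epsilon}\partial_1^{\epsilon})(1 - t^{\epsilon}\partial_2^{\epsilon})(h' + th)
\end{equation}
are therefore divisible by $\ell^q$. In the linear case, put $Q = \partial_1\partial_2$ and $S = \partial_1 + \partial_2$. The coefficients of \eqref{eqn:twofactors} are
\[
h', \qquad h - Sh', \qquad Qh' - Sh, \qquad Qh,
\]
and $S$ preserves divisibility by $\ell^q$ because $S\ell = 0$. In the symplectic case, put $Q = \partial_1^2 + \partial_2^2$. The first four coefficients are then $h'$, $h$, $-Qh'$ and $-Qh$. In both cases we conclude that $h'$, $h$, $Qh'$ and $Qh$ are divisible by $\ell^q$.

For $d \geq 2$ and any polynomial $R$ one has
\[
Q(\ell^d R) \equiv \kappa\, d(d-1)\,\ell^{d-2}R \pmod{\ell^{d-1}},
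\]
with $\kappa = -1$ in the linear case and $\kappa = 2$ in the symplectic case. Thus $Q$ lowers an order of vanishing $d \geq 2$ by exactly $2$. Since $q \geq 2$, each of $h'$ and $h$ is either zero or vanishes to order at least $q+2$ along $\ell$. The second alternative is excluded by Lemma \ref{lem:lefschetz}(ii), and we have a contradiction.
\end{proof}

\section{Extremal contractions and $\pone$-bundles}
\label{s:contractions}
We now turn the estimates of the previous section into geometry. Theorem \ref{thm:amplecone} rules out birational elementary contractions, and Theorem \ref{thm:ponebundles} rules out jumping fibers of $\pone$-fibrations.

\begin{notation}
\label{notation:setup}
Until the end of the proof of Theorem \ref{thm:main}, $k \geq 3$ and $X$ is a Fano manifold. We fix an isomorphism of graded rings $\theta: H^*(F_k,\Z) \to H^*(X,\Z)$ and use it to identify the two rings. Then $\dim X = n$, and the two integration maps agree up to sign.
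\end{notation}

\subsubsection*{Two consequences of the ring structure}
\begin{lem}
\label{lem:parity}
One has $c_1(X) \equiv (m+1)(x_1 + \cdots + x_k) \bmod 2$.
\end{lem}

\begin{proof}
The mod $2$ cohomology is generated in degree $2$ and vanishes in odd degrees. By the Cartan formula, $Sq^2$ is the derivation that sends each $x_i$ to $x_i^2$, so it commutes with $\theta$. On a closed oriented $2n$-manifold, Wu's formula characterizes $w_2$ by the identity $Sq^2 z = w_2 z$ for $z$ of degree $2n-2$. Hence $\theta$ preserves $w_2$, and Lemma \ref{lem:ring}(iv) applies.
\end{proof}

\begin{lem}
\label{lem:contracted}
Let $f: X \to M$ be an elementary contraction whose extremal ray is spanned by the linear form $\ell$. If $E \subset X$ is an irreducible subvariety and the general fiber of $E \to f(E)$ has dimension $e$, then $P_{[E]}$ is non-zero and divisible by $\ell^e$.
\end{lem}

\begin{proof}
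The polynomial does not vanish at an ample class. Choose $b$ with $\ell(b) = 1$, and write $a = u + \ell(a)b$ with $u \in \ker \ell$. By Theorem \ref{thm:contraction}, $u$ is pulled back from $M$, so $u^j b^{\dim E - j}\cdot E = 0$ for $j > \dim E - e$. Now expand $a^{\dim E} \cdot E$ by the binomial theorem.
\end{proof}

\subsubsection*{The ample cone}
\begin{thm}
\label{thm:amplecone}
The ample cone of $X$ is a chamber.
\end{thm}

\begin{proof}
The ample cone is connected and $a^n$ does not vanish on it, so it lies in a chamber. If the inclusion is strict, then the relative interior of some facet of the nef cone meets this chamber. Let $\ell$ span the dual extremal ray and let $f$ be the corresponding elementary contraction. The facet contains classes with $a^n \neq 0$, so $\ell$ is not a root and $f$ is birational.

Take $E$, $e$ and $\lambda$ as in Theorem \ref{thm:IW}, and let $q \geq 1$ be the codimension of $E$. That theorem, together with Lemmas \ref{lem:contracted} and \ref{lem:lefschetz}(i), gives
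\[
q + \lambda - 1 \leq e \leq \ord_{\ell} P_{[E]} \leq q.
\]
Hence $\lambda = 1$ and $\ord_{\ell}P_{[E]} = q$. Since $\lambda = 1$, the class $c_1(X)$ is not divisible by $2$, so $m$ is even by Lemma \ref{lem:parity}. In the symplectic case $m$ is odd. We are therefore in the linear case with $m \geq 2$, and this contradicts Proposition \ref{prop:nonroot}.
\end{proof}

\begin{notation}
\label{notation:normalized}
Composing $\theta$ with a symmetry from Lemma \ref{lem:ring}(iii), we assume from now on that the ample cone of $X$ is the chamber \eqref{eqn:chamber}. In the symplectic case we take $p = k$ and $r = 0$, and write $F_{p,r} = F_k$. Thus $\theta$ identifies the ample cones of $F_{p,r}$ and $X$, and hence also their integration maps. For $1 \leq i < k$ with $i \neq p$, the form $a_i - a_{i+1}$ spans an extremal ray of $X$. We write $f_i: X \to M_i$ for its contraction.
\end{notation}

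\subsubsection*{Projectivizations of rank $2$ bundles}
\begin{thm}
\label{thm:ponebundles}
Each $f_i$ is the projectivization of a rank $2$ vector bundle. Its fibers have class $a_i - a_{i+1}$, and its relative tangent bundle is $\OO(x_i - x_{i+1})$.
\end{thm}

\begin{proof}
Write $f: X \to M$ for $f_i$ and put $\ell = a_i - a_{i+1}$. The polynomial \eqref{eqn:volume} vanishes to order one along $\ell$, so $a^n = 0$ and $a^{n-1} \neq 0$ for general $a \in \ker \ell$. Hence $\dim M = n-1$. As $X$ is Fano, $f$ is smooth with fibers $\pone$ over a dense open set $M^{\circ}$, and such a fiber $C$ satisfies $c_1(X) \cdot C = 2$. The class of $C$ is $d\ell$, where $d = x_i \cdot C$ is a positive integer. By Lemma \ref{lem:parity} the integer $\ell(c_1(X))$ is even, so $d = 1$.

The components of an effective $1$-cycle of class $\ell$ lie on the extremal ray, so each has positive degree with respect to $x_i$. Such a cycle is therefore irreducible and reduced. Apply Theorem \ref{thm:unsplit} to a component $M'$ containing the fibers of $f$ over $M^{\circ}$. Let $\rho: \U \to M'$ be the universal family and $\nu: \U \to X$ the evaluation morphism. All members of the family are contracted by $f$, and those that meet $f^{-1}(M^{\circ})$ are fibers of $f$. Thus $\nu$ is birational, and it is finite over $f^{-1}(M^{\circ})$, hence an isomorphism there.

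Suppose that $\nu$ is not an isomorphism. Since $X$ is smooth, the exceptional locus of $\nu$ contains a prime divisor $D$, and $E = \nu(D)$ has codimension $q \geq 2$ \cite[1.40]{DebarreBook}. The divisor $D$ misses the general fiber of $\rho$, so $D = \rho^{-1}(D')$ for a prime divisor $D' \subset M'$. The variety $D \times_{D'} D$ is irreducible of dimension $n$. By the last assertion of Theorem \ref{thm:unsplit}, its map to $X \times X$ is generically finite onto its image. This image is an $n$-dimensional subvariety of $E \times_M E$ that surjects onto $E$ under the first projection. The general fiber of $E \to f(E)$ therefore has dimension at least $n - \dim E = q$. By Lemma \ref{lem:contracted}, $\ell^q$ divides $P_{[E]} \neq 0$, which contradicts Proposition \ref{prop:root}.

So $\nu$ is an isomorphism. The morphisms $\rho$ and $f$ have connected fibers and normal targets, and they contract the same curves, so they coincide. In particular $f$ is smooth with fibers $\pone$, and $M$ is smooth. Since $\OO(x_i)$ has degree one on the fibers, $X$ is the projectivization of $f_*\OO(x_i)$.

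Let $t = c_1(T_{X/M})$ and $\alpha = x_i - x_{i+1}$. Both have degree $2$ on the fibers, so $u = t - \alpha$ lies in $\ker \ell = \Pic(M) \otimes \R$. The class $t^2$ is pulled back from $M$, so $t^2b^{n-2} = 0$ for all $b \in \ker \ell$. On $F_{p,r}$, the class $\alpha$ is the relative tangent class of the corresponding $\pone$-bundle, so $\alpha^2 b^{n-2} = 0$ as well. Subtracting, and using $u^2b^{n-2} = 0$, we get $t u b^{n-2} = 0$. Thus $\int_M u\, b^{n-2} = 0$ for all $b \in \Pic(M) \otimes \R$. Differentiating in the direction $u$ gives $\int_M u^2 b^{n-3} = 0$. Taking $b$ ample, the Hodge index theorem shows that $u = 0$.
\end{proof}

For $i < p$, put $\E_i = (f_i)_*\OO(x_i)$. The theorem identifies $X$ with the bundle of rank one quotients of $\E_i$, and the relative Euler sequence becomes
\begin{equation}
\label{eqn:euler}
0 \longrightarrow \OO(x_{i+1}) \longrightarrow f_i^*\E_i \longrightarrow \OO(x_i) \longrightarrow 0.
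\end{equation}
For $j < r$, the same holds for $f_{k-j}$ with $y_j$ and $y_{j+1}$ in place of $x_i$ and $x_{i+1}$.

\begin{rem}
The remaining facets of \eqref{eqn:chamber} lie in coordinate hyperplanes, and by \eqref{eqn:volume} their contractions have relative dimension $m$. This proves Theorem \ref{thmintro:contractions} for $m \geq 2$. For $m = 1$, the assertion about these remaining contractions is a consequence of Theorem \ref{thm:main}, whose proof uses only the $f_i$.
\end{rem}

\section{Classification: projective spaces and tautological flags}
\label{s:classification}
In this section we construct an isomorphism $X \to F_{p,r}$. The first step is to show that $x_1$ defines a morphism onto $\PP^{N-1}$. There are two arguments for this, according to whether the model $F_{p,r}$ carries a tautological hyperplane (Proposition \ref{prop:duality}) or not (Proposition \ref{prop:cone}). The $\pone$-bundles $f_i$ then extend the tautological line to a flag. We end with the counterexample for $k = 2$.

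Since $F_{0,k}(V) = F_{k,0}(V^*)$, we may assume that $p \geq 1$. Let $g: X \to Y$ be the contraction defined by the nef class $x_1$, let $H$ be the ample line bundle on $Y$ with $g^*H = \OO(x_1)$, and let $T$ be a general fiber of $g$. By Lemma \ref{lem:ring}, $x_1^N = 0$ and $x_1^{N-1}$ is indivisible. Remark \ref{rem:degree} gives
\begin{equation}
\label{eqn:degreeone}
\dim Y = N-1, \qquad H^{N-1} = 1, \qquad [T] = x_1^{N-1}.
\end{equation}
Lemma \ref{lem:ring}(i) also shows that a class $b \in H^2(X,\Z)$ with $b \cdot [T] = 0$ is an integer multiple of $x_1$. If $r \geq 1$, Lemma \ref{lem:ring}(iii) gives the same statements for the contraction defined by $y_1 = -x_k$. Below, $\PP(V)$ denotes the space of lines in $V$.

\subsubsection*{Incidence divisors}
In the linear case with $r \geq 1$, let $g': X \to Y'$ be the contraction defined by $y_1$. In the symplectic case, let $g' = g$. Define $H'$ and $T'$ accordingly.

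\begin{lem}
\label{lem:incidence}
Let $Z$ be a projective manifold with torsion-free cohomology, let $\Phi: Z \to Y \times Y'$ be a morphism, and let $u$ and $u'$ be the pullbacks of $H$ and $H'$. Assume that $u'^{N-1} \in (u)$ and $u^{N-1} \in (u')$, and that the classes $u^{N-1}u'^{N-2}$ and $u^{N-2}u'^{N-1}$ are indivisible. Then there are isomorphisms of polarized varieties $Y \cong \PP(V)$ and $Y' \cong \PP(V^*)$ under which $\Phi(Z)$ is the incidence divisor.
\end{lem}

\begin{proof}
Put $D = \Phi(Z)$. We have $u^{N-1}u'^{N-1} \in (u^N) = 0$ and $u^{N-1}u'^{N-2} \neq 0$. So $D$ has dimension $2N-3$ and is a prime Weil divisor. By Remark \ref{rem:degree},
\begin{equation}
\label{eqn:bidegree}
D \cdot H^{N-1}H'^{N-2} = D \cdot H^{N-2}H'^{N-1} = 1.
\end{equation}
The class $u$ vanishes on every fiber of $Z \to Y$, and hence so does $u'^{N-1}$. No such fiber can therefore map onto $Y'$. Thus $D$ contains no slice $\{y\} \times Y'$, and by symmetry it contains no slice $Y \times \{y'\}$.

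Next we show that $D$ is Cartier. It is Cartier at its generic point because $Y \times Y'$ is normal, so some prime divisor $\tilde D \subset X \times X$ is mapped onto $D$ by $g \times g'$. Write its class as $b \otimes 1 + 1 \otimes b'$. Since $\tilde D$ misses a general fiber $T \times T'$, we have $b \cdot [T] = 0$ and $b' \cdot [T'] = 0$. Hence $\OO(\tilde D)$ is the pullback of $H^{\otimes e} \boxtimes H'^{\otimes e'}$ for some integers $e$ and $e'$. As $(g \times g')_*\OO = \OO$, the section defining $\tilde D$ is the pullback of a section $s$ of this bundle. The zero set of $s$ is $D$, and $s$ vanishes to order one along $D$ because its pullback vanishes to order one along $\tilde D$. Now \eqref{eqn:degreeone} and \eqref{eqn:bidegree} give $e = e' = 1$.

Write $s = \sum_{j=1}^{d} s_j \otimes s'_j$, where the $s_j \in H^0(Y,H)$ are linearly independent, as are the $s'_j \in H^0(Y',H')$. Since $D$ contains no slice, the $s_j$ have no common zero. They define a finite morphism $Y \to \PP^{d-1}$. As $H^{N-1} = 1$, this morphism is birational onto a linear subspace, which is all of $\PP^{d-1}$ by linear independence. It is therefore an isomorphism, and $d = N$. The same applies to $Y'$, and $s$ becomes the standard pairing.
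\end{proof}

\begin{prop}
\label{prop:duality}
\begin{itemize}
\item[i)] In the linear case with $p,r \geq 1$, there are isomorphisms of polarized varieties $Y \cong \PP(V)$ and $Y' \cong \PP(V^*)$ such that $g'(z)$ annihilates $g(z)$ for all $z \in X$.
\item[ii)] In the symplectic case, there is an isomorphism of polarized varieties $Y \cong \PP(V)$ such that $g(z)$ and $g(z')$ are orthogonal whenever $f_1(z) = f_1(z')$.
\end{itemize}
\end{prop}

\begin{proof}
For (i), take $Z = X$ and $\Phi = (g,g')$, so that $u = x_1$ and $u' = -x_k$. Here $m_2 = N-2$, and the hypotheses of Lemma \ref{lem:incidence} follow from Lemma \ref{lem:ring}(i)--(iii).

For (ii), take $Z = X \times_{M_1} X$ and $\Phi = g \times g$. The first projection makes $Z$ the projectivization of $f_1^*\E_1$. By \eqref{eqn:euler},
\[
H^*(Z,\Z) = H^*(X,\Z)[u']/\big((u'-x_1)(u'-x_2)\big), \qquad u = x_1.
\]
In particular $u'^j \equiv x_2^{j-1}u'$ modulo $u$, for $j \geq 1$. Here $m_2 = N-3$. Lemma \ref{lem:ring} shows that $u'^{N-1} \in (u)$ and that $u^{N-1}u'^{N-2} = x_1^{N-1}x_2^{N-3}u'$ is indivisible. The other two hypotheses of Lemma \ref{lem:incidence} follow by exchanging the factors of $Z$. Thus $Y \cong \PP^{N-1}$, and $\Phi(Z)$ is the zero locus of a non-degenerate bilinear form. This form is alternating because $\Phi(Z)$ contains the diagonal. All symplectic spaces of dimension $N$ are isomorphic, so (ii) follows.
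\end{proof}

\subsubsection*{The cone of lines through a point}
\begin{prop}
\label{prop:cone}
In the linear case with $p = k$, one has $(Y,H) \cong (\PP(V),\OO(1))$.
\end{prop}

\begin{proof}
The general fiber $T$ is a Fano manifold lying over a smooth point $y \in Y$. Since $\OO(x_1)$ is trivial on $T$ and $\omega_2 = x_1 + x_2$ is nef, the line bundle $L = \OO(x_2)|_T$ is nef. By \eqref{eqn:degreeone} and Lemma \ref{lem:ring}, we have $x_2^{N-1}[T] = 0$, while $x_2^{N-2}[T]$ is indivisible. So the target of the contraction of $T$ defined by $L$ has dimension $N-2$ and degree one. The finitely generated graded ring $R = \bigoplus_{j \geq 0} H^0(T,L^{\otimes j})$ therefore satisfies
\begin{equation}
\label{eqn:growth}
\dim (R_0 \oplus \cdots \oplus R_j) \sim \frac{j^{N-1}}{(N-1)!} \qquad (j \to \infty).
\end{equation}

Let $S = T \times_{M_1} X$, which is the bundle of rank one quotients of $f_1^*\E_1|_T$. Let $\gamma: S \to Y$ be the second projection followed by $g$, so that $\gamma^*H = \OO_S(1)$. Since $H^1(T,L) = 0$, the restriction of \eqref{eqn:euler} to $T$ splits, and $f_1^*\E_1|_T \cong L \oplus \OO_T$. The section ring of $\OO_S(1)$ is thus $R[\zeta]$, with $\zeta$ of degree one, and the Stein factorization of $\gamma$ is
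\[
S \longrightarrow \Proj R[\zeta] \longrightarrow Y.
\]
By \eqref{eqn:growth}, the middle term has dimension $N-1$ and degree one with respect to the pullback of $H$. The second map is therefore finite and birational. As $Y$ is normal, it is an isomorphism.

The diagonal section $T \to S$ corresponds to the quotient $L \oplus \OO_T \to \OO_T$, so every element of $R$ of positive degree vanishes on it. This section is mapped to $y$. Hence $y$ is the vertex of the affine cone $\Spec R = \{\zeta \neq 0\}$. Since $y$ is a smooth point, $R$ is a polynomial ring on homogeneous generators, of degrees $w_1,\ldots,w_{N-1}$ say. By \eqref{eqn:growth}, $w_1 \cdots w_{N-1} = 1$. So $R[\zeta]$ is a polynomial ring on $N$ generators of degree one.
\end{proof}

\subsubsection*{Construction of the flags}
In every case we now have a morphism $g: X \to \PP(V)$ with $g^*\OO(1) = \OO(x_1)$. Equivalently, we have a line subbundle $\V_1 \cong \OO(-x_1)$ of $V \otimes \OO_X$. Put $\V_0 = 0$.

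\begin{lem}
\label{lem:flag}
The bundle $\V_1$ extends to a flag of subbundles $\V_1 \subset \cdots \subset \V_p \subset V \otimes \OO_X$ with the following properties.
\begin{itemize}
\item[i)] One has $\V_i/\V_{i-1} \cong \OO(-x_i)$.
\item[ii)] For $j \neq i$, the subspace $\V_i(z) \subset V$ is constant along the fibers of $f_j$.
\item[iii)] For $i < p$, the subspace $\V_{i+1}(z)$ is spanned by the $\V_i(z')$ with $f_i(z') = f_i(z)$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $\V_1,\ldots,\V_i$ have been constructed and satisfy (i). The morphism from $X$ to the Grassmannian defined by $\V_i$ pulls the Pl\"ucker class back to $\omega_i$. For $j \neq i$ this class has degree zero on the fibers of $f_j$, which proves (ii).

Now let $i < p$. By (ii), $\V_{i-1} = f_i^*\V'$ for a subbundle $\V' \subset V \otimes \OO_{M_i}$. Let ${\mathcal Q}$ be the quotient bundle. The surjection $f_i^*{\mathcal Q}^* \to (\V_i/\V_{i-1})^* = \OO(x_i)$ induces a map ${\mathcal Q}^* \to \E_i$. This map is surjective, because a base-point free subspace of $H^0(\pone,\OO(1))$ is the whole space. Dually, $\E_i^*$ is a rank $2$ subbundle of ${\mathcal Q}$. Define $\V_{i+1}$ by $\V_{i+1}/\V_{i-1} = f_i^*\E_i^*$. Then (i) follows from \eqref{eqn:euler}. Along a fiber of $f_i$, the line $\V_i/\V_{i-1}$ runs through all lines in the corresponding fiber of $\E_i^*$, which gives (iii).
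\end{proof}

If $r \geq 1$, the same construction applies to $g'$ and the contractions $f_{k-1},\ldots,f_{p+1}$. It yields a flag $\W_1 \subset \cdots \subset \W_r \subset V^* \otimes \OO_X$ with $\W_j/\W_{j-1} \cong \OO(-y_j)$, which satisfies the analogues of (ii) and (iii) with $f_{k-j}$ attached to $\W_j$.

\subsubsection*{The main theorem}
\begin{thm}
\label{thm:main}
Suppose $k \geq 3$, $X$ is a Fano manifold, and $\theta: H^*(F_k,\Z) \to H^*(X,\Z)$ is an isomorphism of graded rings. Then $\theta$ is induced by a diffeomorphism $X \to F_k$ that is biholomorphic for some invariant complex structure on $F_k$. In particular, $X$ is isomorphic to some $F_{p,r}(V)$ with $p + r = k$ in the linear case, and to $F_k(V)$ in the symplectic case.
\end{thm}

\begin{proof}
The symmetries of Lemma \ref{lem:ring}(iii) are diffeomorphisms that permute the invariant complex structures, so we may adopt Notation \ref{notation:normalized}. We first check that the flags constructed above define a morphism to $F_{p,r}$. In the linear case with $r = 0$ there is nothing to check.

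Consider the linear case with $r \geq 1$. By Proposition \ref{prop:duality}(i), $\W_1$ annihilates $\V_1$. The bundle $\W_1$ is constant along the fibers of $f_1,\ldots,f_{p-1}$, so Lemma \ref{lem:flag}(iii) shows inductively that $\W_1$ annihilates $\V_p$. The bundle $\V_p$ is constant along the fibers of $f_{k-1},\ldots,f_{p+1}$, and the same argument shows that $\W_r$ annihilates $\V_p$.

In the symplectic case, $\V_2$ is isotropic by Proposition \ref{prop:duality}(ii) and Lemma \ref{lem:flag}(iii). Suppose that $\V_i$ is isotropic, where $2 \leq i < k$. Then $\V_{i-1} \perp \V_i$. Moving along the fibers of $f_i$, on which $\V_{i-1}$ is constant, we obtain $\V_{i-1} \perp \V_{i+1}$. Moving along the fibers of $f_{i-1}$, on which $\V_{i+1}$ is constant, we obtain $\V_i \perp \V_{i+1}$. The form is alternating and $\V_i$ has corank one in $\V_{i+1}$, so $\V_{i+1}$ is isotropic. By induction $\V_k$ is isotropic.

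In all cases we obtain a morphism $\varphi: X \to F_{p,r}$ with $\varphi^*x_i = \theta(x_i)$ for every $i$. Hence $\varphi^* = \theta$. Since $\theta$ preserves ample classes, $\varphi$ is finite. Since $\theta$ preserves the integration maps, $\varphi$ has degree one. A finite birational morphism onto a smooth variety is an isomorphism.
\end{proof}

\subsubsection*{Two-step flags: an example}
The following construction is known from the study of Fano deformations; see \cite{WW,Li}. It shows that the bound $k \geq 3$ in Theorem \ref{thm:main} cannot be lowered to $k \geq 2$.

\begin{ex}
\label{ex:twostep}
Let $N \geq 4$ be even, and choose an auxiliary symplectic form on $V$. On $\PP(V)$, the bundle
\[
E = (V_1^{\perp}/V_1) \oplus (V/V_1^{\perp}) = (V_1^{\perp}/V_1) \oplus \OO(1)
\]
has the same Chern classes as $V/V_1$. The variety $X$ of lines in $E$ therefore has the integral cohomology ring of the variety $F_2$ of all flags $V_1 \subset V_2 \subset V$, and
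\[
c_1(X) = 2x_1 + (N-1)(x_1+x_2).
\]
The bundle $E^*(1)$ is the direct sum of $\OO$ and a quotient of $\Omega^1_{\PP(V)}(2)$, so it is globally generated. Thus $x_1 + x_2$ is nef and relatively ample over $\PP(V)$, and $X$ is Fano.

By \eqref{eqn:volume}, the general fiber of the contraction defined by $x_1 + x_2$ is a curve. However, this contraction maps the section $\PP^{N-1} \subset X$ given by the summand $\OO(1)$ to a point. Contractions of a homogeneous variety are equidimensional, so $X$ is not homogeneous. This is the kind of jumping fiber that Proposition \ref{prop:root} excludes when $k \geq 3$.
\end{ex}

\end{document}
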